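# The self-energy of uniformly convex gradient fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we study the Ginzburg–Landau $\nabla\phi$ model in dimension $d\ge2$, for a smooth uniformly convex potential that need not be close to quadratic. The inverse of its covariance has the form $\nabla^*(\bar a-\Sigma)\nabla$, where $\Sigma$ is the self-energy. We prove that $|\Sigma(x)|\le K|x|^{-2d+\epsilon}$ for every tilt, and that $|\Sigma(x)|\le K|x|^{-3d+\epsilon}$ for even potentials at zero tilt. These are the exponents predicted by perturbation theory. It follows that the gradient covariance agrees with that of a finite-range Gaussian field up to errors of the same orders. The proof freezes the local mean of the field, which splits the model into a massive part and a nearly Gaussian part.

**Keywords:** gradient interface model, effective action, self-energy, Helffer–Sjöstrand representation, stochastic homogenization.

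**AMS Subject Classification:** 60K35, 82B20, 35B27.

## 1 Introduction

Let $d\ge2$ and let $\mathbb T=(\mathbb Z/N\mathbb Z)^d$, with graph distance $|\cdot|$. For $\phi:\mathbb T\to\mathbb R$, put $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$. We consider the probability measure
$$\mathbb P(d\phi)\propto e^{-H(\phi)}d\phi,\qquad H(\phi)=\sum_{x\in\mathbb T}\sum_{i=1}^dV_i(\nabla_i\phi(x)),\tag{1.1}$$
on fields with $\sum_x\phi(x)=0$, where the $V_i$ are uniformly convex. The choice $V_i(s)=V(s+u_i)$ describes an interface with potential $V$ and tilt $u$.

The effective action of the model is the least entropy needed to prescribe the mean field:
$$\alpha\longmapsto\min\Big\{\operatorname{Ent}(\nu\,|\,\mathbb P):\ \int\phi\,d\nu=\alpha\Big\}.$$
The Lagrange multiplier of the constraint is an external field, and the Hessian at $\alpha=0$ is the inverse of the covariance operator $\mathcal C$ of $\phi$.

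For a random variable $F$, let $F^\perp$ be $F$ minus its $L^2$ projection onto the affine functions of $\phi$. Define
$$\bar a=\operatorname{diag}\big(\mathbb EV_i''(\nabla_i\phi(0))\big),\qquad \Sigma_{ij}(x)=\mathbb E\big[V_i'(\nabla_i\phi(0))^\perp\,V_j'(\nabla_j\phi(x))^\perp\big].$$
Then $\mathcal C^{-1}=\nabla^*(\bar a-\Sigma)\nabla$, and $\Sigma$ is called the self-energy. In perturbation theory, an irreducible diagram joins $0$ to $x$ by at least two lines, each of size $|x|^{-d}$. If the potentials are even, it needs at least three. This leads to the following question.

**Problem (SE).** *Does $\Sigma$ decay with exponent $2d$, and with exponent $3d$ in the even case, when the potentials are far from quadratic?*

For quadratic potentials, $\Sigma=0$. Small perturbations of this case can be treated by the renormalization group, and Gawędzki and Kupiainen [15] obtained the long-distance behaviour of their correlations in this way.

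For general uniformly convex potentials, the main tools are the Brascamp–Lieb inequality [6] and the Helffer–Sjöstrand representation [17]. Funaki and Spohn [14] classified the infinite-volume states. Naddaf and Spencer [22] proved that the scaling limit is Gaussian; see also Giacomin, Olla and Spohn [16]. Delmotte and Deuschel [9] bounded the gradient covariance by $K|x|^{-d}$. Quantitative homogenization of the model was developed by Conlon and Fahim [8], Armstrong and Wu [2], and Armstrong and Dario [1]. The non-perturbative results on the two-point function that we know identify its leading term and gain a small power in the error. They do not determine the higher terms or the decay of $\Sigma$.

The closest results on a self-energy concern a different model, the elliptic equation with independent random coefficients. At small contrast, Bourgain [5] proved decay $|x|^{-2d+\epsilon}$ for the kernel of the averaged operator, and Kim and Lemm [20] improved this to $|x|^{-3d+\epsilon}$. Consequences were derived in [11, 19], and Duerinckx [10] obtained non-perturbative results toward the corresponding conjecture of Bourgain and Spencer. These results do not apply to (1.1). Its Helffer–Sjöstrand coefficients depend on time and have power-law correlations.

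We answer Problem (SE) affirmatively, up to an arbitrarily small loss in the exponent. The same bounds hold for the nonlinear parts of arbitrary local observables. As a consequence, the gradient covariance has an asymptotic expansion through $d$ orders, and through $2d$ orders in the even case. The method is to freeze a noisy local mean of $\phi$ at a scale $\ell$ slightly below $|x|$. Given this mean, the field has correlation length $\ell$. Conditional expectations depend almost linearly on the frozen mean, and the linear part cancels exactly from $\Sigma$.

Several ingredients have earlier sources. Conditioning on a noisy field underlies block spins, the Polchinski flow and stochastic localization [4, 13]. The repeated use of a Poincaré inequality is in the spirit of [7]. Section 4 uses the stationarity argument of [9], and proves a version for our dynamics of the moment bounds of Marahrens and Otto [21]. Lemma 5.1 is a counterpart of the annealed Calderón–Zygmund estimates of [12].

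Section 2 states the results. Section 3 collects preliminary estimates, and Section 4 bounds the gradients of the heat kernel. Section 5 treats the dependence on the frozen mean. Section 6 recombines the two parts, and Section 7 concludes. The letters $K$ and $c$ denote large and small positive constants that may change between occurrences. They never depend on $N$ or $\ell$.

## 2 Main results

We use the following notation.

- $|u|_p$ is the $\ell^p$ norm of a field, and $\|Z\|_p$ is the $L^p$ norm of a random variable.
- $\Delta=\nabla^*\nabla\ge0$, and $\langle t\rangle=1+t$.
- A *local observable* is a $C^3$ function $F$ of finitely many gradients near the origin, whose derivatives of orders $1,2,3$ are bounded. Its translate by $x$ is $F_x$.

Assumption (H1) is in force throughout. Assumption (H2) is used only where stated.

**(H1)** $V_i\in C^4(\mathbb R)$, $0<\lambda\le V_i''\le\Lambda$, and $|V_i'''|,|V_i''''|\le\Lambda$.

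**(H2)** Each $V_i$ is even.

We begin with the identity quoted in the introduction.

**Lemma 2.1.** *On fields with zero sum, $\mathcal C^{-1}=\nabla^*(\bar a-\Sigma)\nabla$.*

Next we freeze the local mean. Fix an integer $\ell\ge1$ with $4\ell+1\le N$. Let $\chi$ be the operator that averages over translates of $\{-\ell,\dots,\ell\}^d$, and put
$$M=\ell^{-2}\chi^2,\qquad L=\Delta+\ell^{-2}.$$
The symbol of $\chi$ is at least $1/2$ for $|k|\le c/\ell$. Hence
$$cL\le\lambda\Delta+M\le\Lambda\Delta+M\le KL.\tag{2.1}$$
Give the pair $(\phi,y)$ the density proportional to
$$\exp\Big(-H(\phi)-\frac1{2\ell^2}|\chi\phi-y|_2^2\Big),\qquad \phi\in\mathbb R^{\mathbb T},\quad \sum_xy_x=0.\tag{2.2}$$
Equivalently,
$$\phi=\phi^\circ+m,\qquad y=\chi\phi^\circ+\ell\xi.\tag{2.3}$$
Here $\phi^\circ$ has law (1.1), $m$ is a centered Gaussian constant, $\xi$ is a standard Gaussian vector with zero sum, and the three are independent. Thus $\nabla\phi$ has the same law as before.

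For a function $G$ of $\phi$, let $\widetilde G(y)=\mathbb E[G\,|\,y]$. Formula (2.2) defines $\widetilde G(y)$ for all $y\in\mathbb R^{\mathbb T}$. Let $\rho[G]$ be $\widetilde G$ minus its projection onto the affine functions of $y$, and put $r(G)=\|\rho[G]\|_2^2$. Problem (SE) now splits in two.

**Problem 1.** *Show that the contribution of the frozen model to $\Sigma$ has range $\ell$.*

**Lemma 2.2.** *For local observables $F$ and $G$,*
$$\big|\mathbb E[F^\perp G_x^\perp]\big|\le K\ell^Ke^{-c|x|/\ell}+K\Big(r(F)+r(G)+\sum_ir(\nabla_i\phi(0))+r(\ell^{-1}\phi(0))\Big).$$

**Problem 2.** *Show that conditional expectations are nearly affine in $y$.*

We write $\partial_z=\partial/\partial y_z$.

**Lemma 2.3.** *Let $G$ be a local observable or $\ell^{-1}\phi(0)$. For $1\le j\le3$ and $\epsilon>0$,*
$$\big|\partial_{z_1}\cdots\partial_{z_j}\widetilde G\big|\le K\ell^Ke^{-c\max_i|z_i|/\ell},\qquad \big\|\partial_{z_1}\cdots\partial_{z_j}\widetilde G\big\|_2\le K\ell^{-j(d+1)+\epsilon}.$$

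**Lemma 2.4.** *For the same $G$, we have $r(G)\le K\ell^{-2d+\epsilon}$. If (H2) holds and $G$ is odd, then $r(G)\le K\ell^{-3d+\epsilon}$.*

Together, these lemmas give the main theorem.

**Theorem 2.5.** *Let $F,G$ be local observables and let $\epsilon>0$. Put $n=3$ if (H2) holds and $F,G$ are odd, and put $n=2$ otherwise. Then, for all $N$ and $x$,*
$$\big|\mathbb E[F^\perp G_x^\perp]\big|\le K(1+|x|)^{-nd+\epsilon}.$$
*The constant depends only on $d,\lambda,\Lambda,\epsilon$ and on the supports and derivative bounds of $F,G$. In particular,*
$$|\Sigma(x)|\le K(1+|x|)^{-2d+\epsilon}\quad\text{under (H1)},$$
$$|\Sigma(x)|\le K(1+|x|)^{-3d+\epsilon}\quad\text{under (H1) and (H2)}.$$

**Corollary 2.6.** *Consider any weak limit point, as $N\to\infty$, of the law of $\nabla\phi$, and put $\mathcal G_{ij}(x)=\operatorname{Cov}(\nabla_i\phi(x),\nabla_j\phi(0))$. Let $n=3$ under (H2), and $n=2$ otherwise.*

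*There is a Gaussian field $\phi^g$, whose inverse covariance $\nabla^*B^g\nabla$ is elliptic and has finite range, with the following properties. If $\mathcal G^g$ is its gradient covariance, then for some constant $c_*$ and every $\epsilon>0$,*
$$\mathcal G(x)=\mathcal G^g(x)+O(|x|^{-nd+\epsilon}),$$
$$\operatorname{Var}(\phi(x)-\phi(0))=\operatorname{Var}(\phi^g(x)-\phi^g(0))+c_*+O(|x|^{2-nd+\epsilon}).$$
*In particular, $\mathcal G$ is a sum of smooth homogeneous functions of degrees $-d,-d-1,\dots,-nd+1$, plus $O(|x|^{-nd+\epsilon})$.*

**Remark 2.7.** Under (H2), an even observable satisfies $F^\perp=F-\mathbb EF$. Its correlations therefore decay like $|x|^{-2d+\epsilon}$ and are absolutely summable.

**Remark 2.8.** The exponents for general observables cannot be increased. Take $V_i(s)=s^2/2$, and write $g(x)=\operatorname{Cov}(\nabla_1\phi(0),\nabla_1\phi(x))$. Then
$$\mathbb E[F^\perp F_x^\perp]=\begin{cases}e^{-g(0)}(\cosh g(x)-1),&F=\cos\nabla_1\phi(0),\\ e^{-g(0)}(\sinh g(x)-g(x)),&F=\sin\nabla_1\phi(0).\end{cases}$$
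In infinite volume, $|g(x)|\asymp|x|^{-d}$ along the first axis.

For $V_i(s)=s^2/2-\delta\cos s$ with $|\delta|\le1/2$, Theorem 2.5 gives $|\Sigma(x)|\le K\delta^2(1+|x|)^{-3d+\epsilon}$. As $\delta\to0$, the quantity $\delta^{-2}\Sigma_{11}$ tends to the second expression above. So no exponent larger than $3d$ holds uniformly in $\delta$ and $N$.

## 3 Preliminary estimates for the frozen model

We first recall three inequalities [3, 6]. Suppose that a density $e^{-\mathcal H}$ on a Euclidean space satisfies $0<A_-\le\mathcal H''\le A_+$. Then its covariance matrix is at least $A_+^{-1}$, and
$$\operatorname{Var}Z\le\mathbb E\langle\partial Z,A_-^{-1}\partial Z\rangle,\qquad \|Z-\mathbb EZ\|_p\le K_p\sup\langle\partial Z,A_-^{-1}\partial Z\rangle^{1/2}.\tag{3.1}$$
We also use the second inequality on Wiener space, with the Cameron–Martin norm.

Let $W$ be a family of two-sided Brownian motions indexed by $\mathbb T$ and independent of $y$. Consider
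$$d\phi_t=-\big[\nabla^*V'(\nabla\phi_t)+\ell^{-2}\chi(\chi\phi_t-y)\big]dt+\sqrt2\,dW_t,\qquad t\in\mathbb R.\tag{3.2}$$
By (2.1), solutions with the same noise approach each other exponentially. Hence there is a unique stationary solution, and it is a function of $(y,W)$. Given $y$, it is reversible and has the conditional law of $\phi$ as its marginal. Adding a constant to $y$ adds the same constant to $\phi_t$.

Put $a_t=V''(\nabla\phi_t)$. The law of $a$ is invariant under translations of space and time, and under time reversal. Let $P(t,s)$ and $U(t,s)$ be the propagators of
$$\partial_t+\nabla^*a_t\nabla\qquad\text{and}\qquad\partial_t+\nabla^*a_t\nabla+M,$$
respectively.

The drift in (3.2) is $C^3$ with bounded derivatives. Together with the contraction, this allows us to differentiate $\phi_t$ three times in $y$, and to differentiate it in Cameron–Martin directions. If $y$ moves with velocity $\dot y$ and $W$ with velocity $\int h\,dt$, then
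$$\dot\phi_t=\int_0^\infty U(t,t-\sigma)\big(\ell^{-2}\chi\dot y+\sqrt2\,h_{t-\sigma}\big)d\sigma.\tag{3.3}$$
The Helffer–Sjöstrand representation [17, 16] reads
$$\operatorname{Cov}(G,G'\,|\,y)=\int_0^\infty\mathbb E_W\big\langle\partial_\phi G(\phi_t),U(t,0)\,\partial_\phi G'(\phi_0)\big\rangle dt.\tag{3.4}$$

The matrix $P$ is doubly stochastic. We use the discrete Nash–Aronson estimates [16, Appendix B], which hold for every time-dependent $a$ with values in $[\lambda,\Lambda]$. There is $\alpha\in(0,1]$ such that, for $0\le t\le N^2$ and $P=P(s+t,s)$,
$$P(x,z)\le K\langle t\rangle^{-d/2}e^{-c|x-z|/\sqrt{\langle t\rangle}},\tag{3.5}$$
$$|P(x,z)-P(x',z')|\le K\Big(\frac{|x-x'|+|z-z'|}{\sqrt{\langle t\rangle}}\Big)^{\alpha}\langle t\rangle^{-d/2}.\tag{3.6}$$
The torus versions follow from those on $\mathbb Z^d$ by interpolating between the two bounds and periodizing.

Put $\beta=\alpha/4$. Taking the geometric mean of (3.5) and (3.6), we get for every edge $e$
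$$|P(s+t,s)\nabla^*\delta_e|_1\le K\langle t\rangle^{-\beta},\qquad|P(s+t,s)\nabla^*\delta_e|_2\le K\langle t\rangle^{-d/4-\beta}.\tag{3.7}$$

**Lemma 3.1.** *There is $\gamma>0$ such that, for every complex field $\omega$ with $|\nabla\omega|_\infty\le\gamma/\ell$,*
$$\operatorname{Re}\big\langle u,e^\omega(\nabla^*a\nabla+M)e^{-\omega}u\big\rangle\ge c\langle u,Lu\rangle.\tag{3.8}$$
*Moreover, $U=U(s+t,s)$ is a contraction on $\ell^2$, and both $U$ and its transpose satisfy*
$$|U(x,z)|\le e^{-ct/\ell^2-\gamma|x-z|/\ell},\qquad|U\nabla^*\delta_e|_2\le K\langle t\rangle^{-1/2-\beta}e^{-ct/\ell^2}.\tag{3.9}$$

*Proof.* Conjugation changes the quadratic form of $\nabla^*a\nabla$ by at most
$$K\gamma\ell^{-1}|u|_2|\nabla u|_2+K\gamma^2\ell^{-2}|u|_2^2.$$
The kernel of $M$ is nonnegative, has range $K\ell$ and has row sums $\ell^{-2}$. So its form changes by at most $K\gamma\ell^{-2}|u|_2^2$. For small $\gamma$, (3.8) follows from (2.1).

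Consequently $e^\omega Ue^{-\omega}$ has norm at most $e^{-ct/\ell^2}$. The choice $\omega=\gamma|\cdot-z|/\ell$ gives the first bound in (3.9).

For the second bound, take $s=0$ and $v_t=P(t,0)\nabla^*\delta_e$. Then
$$U(t,0)\nabla^*\delta_e=v_t-\int_0^tU(t,\tau)Mv_\tau\,d\tau,\qquad|Mv_\tau|_2\le K\ell^{-2-d/2}|v_\tau|_1.$$
For $t\le\ell^2$, (3.7) bounds the left side by $K\langle t\rangle^{-d/4-\beta}$, and $d/4\ge1/2$. For larger $t$, use the exponential contraction. The transpose solves an equation of the same type. ∎

We call a $C^1$ function $Z(y)$ *localized* if it is invariant under adding constants to $y$, and $|\partial_zZ|\le K\ell^Ke^{-c|z|/\ell}$ for all $y$ and $z$.

**Lemma 3.2.** *If $Z$ is localized, then for all $\epsilon,D>0$ and $p\ge1$,*
$$\operatorname{Var}Z\le K\ell^{d+2+\epsilon}\max_z\|\partial_zZ\|_2^2+K\ell^{-D},\tag{3.10}$$
$$\|Z-\mathbb EZ\|_p\le K\ell^{1+\epsilon}\sup_y|\partial Z|_2+K\ell^{-D}.\tag{3.11}$$

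*Proof.* The vector $q=\partial Z$ has zero sum. Apply (3.1) in the variables $(\phi^\circ,\xi)$ of (2.3). The quadratic form that appears is at most
$$\ell^2|q|_2^2+\lambda^{-1}\langle q,\Delta^{-1}q\rangle.$$
Let $Q$ be the cube of radius $R=\ell^{1+\epsilon}$ about $0$, or the whole torus if that cube does not fit. For a field $u$ with average $u_Q$ on $Q$, we have $\langle q,u\rangle=\sum_zq_z(u_z-u_Q)$. Inside $Q$, use the Poincaré inequality. Outside $Q$, use $|u_z-u_Q|\le K(|z|+R)|\nabla u|_2$ and the decay of $q$. This gives
$$\langle q,\Delta^{-1}q\rangle^{1/2}\le KR|q|_2+K\ell^{-D},$$
and (3.11) follows. Since also $|q|_2^2\le\sum_{z\in Q}q_z^2+K\ell^{-D}$, we obtain (3.10) after renaming $\epsilon$ and $D$. ∎

## 4 Gradient estimates for the heat kernel

In this section, we improve the small exponent $\beta$ in (3.7) to almost $1/2$, in all moments. By stationarity, we may write $\mathbb EP(s+t,s)(x,z)=\bar P_t(x-z)$.

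**Lemma 4.1.** *There is $\kappa\in(0,1/4)$ such that, for all $p\ge1$ and $1\le t\le\ell^2$,*
$$\big\|\,|P(s+t,s)\delta_z-\bar P_t(\cdot-z)|_1\big\|_p\le Kt^{-\kappa}.$$

*Proof.* Take $s=0$ and $z=0$. Let $1\le R\le\sqrt t$ be an integer. Let $\psi$ and $\psi'$ be the uniform probability vectors on cubes of side $R$ containing $0$ and $x$. Put $Z=\langle\psi',P(t,0)\psi\rangle$. By (3.6),
$$|Z-P(t,0)(x,0)|\le K(R/\sqrt t)^\alpha t^{-d/2}.\tag{4.1}$$

Let $u_\tau=P(\tau,0)\psi$ and $u'_\tau=P(t,\tau)^\top\psi'$. Duhamel's formula shows that a variation of the trajectory changes $Z$ by
$$\dot Z=\int_0^t\langle g_\tau,\nabla\dot\phi_\tau\rangle d\tau,\qquad g=-V'''(\nabla\phi)\,\nabla u\,\nabla u',$$
where the product is taken edge by edge. The energy identity bounds $\int|\nabla u|_2^2d\tau$ and $\int|\nabla u'|_2^2d\tau$ by $KR^{-d}$. Also $|\nabla u|_\infty\le R^{-d}$. Therefore, in space-time norms,
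$$\|g\|_{L^1}\le KR^{-d},\qquad\|g\|_{L^2}\le KR^{-3d/2}.$$

First vary $W$, with $\|h\|_{L^2}=1$, and split the integral (3.3) at $\sigma=S\ge1$. The part with $\sigma<S$ contributes at most $KS$ to $\|\nabla\dot\phi\|_{L^2}$. By (3.9) and the Cauchy–Schwarz inequality, the part with $\sigma>S$ contributes at most $KS^{-\beta}$ to $\|\nabla\dot\phi\|_{L^\infty}$. With $S=R^{1/2}$,
$$|\dot Z|\le K\big(SR^{-3d/2}+S^{-\beta}R^{-d}\big)\le KR^{-d-\beta/2}.$$
This bound is deterministic. Gaussian concentration gives $\|Z-\mathbb E_WZ\|_p\le KR^{-d-\beta/2}$.

Next vary $y$. By (3.3) and (3.9), $|\nabla\dot\phi_\tau|_\infty\le K\ell^{-1-2\beta}|\dot y|_2$. Hence
$$|\partial\,\mathbb E_WZ|_2\le K\ell^{-1-2\beta}R^{-d}.$$
The function $\mathbb E_WZ$ is localized. Indeed, $|g_\tau(e)|\le Ke^{-c|e|/\ell}$ by (3.5), and $|\partial_z\phi_\tau(x')|\le Ke^{-\gamma|x'-z|/\ell}$ by (3.9). Applying (3.11) with $\epsilon=\beta$, and using $R\le\ell$, we conclude that
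$$\|Z-\mathbb EZ\|_p\le KR^{-d-\beta/2}.$$

Choose $R=\lfloor t^{1/2-\theta}\rfloor$ with $\theta=\beta/(8d+8)$, and combine this with (4.1). For some $\kappa>0$ independent of $p$, we get
$$\|P(t,0)(x,0)-\bar P_t(x)\|_p\le Kt^{-d/2-2\kappa}.$$
Take the geometric mean with (3.5) and sum over $x$. ∎

**Lemma 4.2.** *For $p\ge1$, $\epsilon>0$, $0\le t\le\ell^2$ and $i,j\in\{0,1\}$,*
$$\big\|\nabla_x^i\nabla_z^jP(s+t,s)(x,z)\big\|_p\le K\ell^\epsilon\langle t\rangle^{-(d+i+j)/2}e^{-c|x-z|/\sqrt{\langle t\rangle}},$$
*where $c$ may depend on $\epsilon$.*

*Proof.* Let $e$ be an edge at the origin, and let $v_t=P(t,0)\nabla^*\delta_e$. The sum of $v_t$ is zero, and $|v_t|_1$ is nonincreasing. Call $\theta\in[0,1/2]$ *admissible* if
$$\big\|\,|v_t|_1\big\|_p\le Kt^{-\theta+\epsilon}\qquad(1\le t\le\ell^2)$$
for all $p$ and $\epsilon$. Clearly $0$ is admissible. We show that if $\theta$ is admissible, then so is $(1-2\kappa)\theta+\kappa$.

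We may assume $t\ge4$. The energy identity and (3.5) give
$$\int_{t/4}^{t/2}\mathbb E|\nabla P(\tau,0)\delta_0|_2^2\,d\tau\le Kt^{-d/2}.$$
So there is a deterministic $\tau\in[t/4,t/2]$ with $|\nabla\bar P_\tau|_2^2\le Kt^{-d/2-1}$. Use the Cauchy–Schwarz inequality on the ball of radius $t^{1/2+\epsilon}$, and (3.5) outside it. This yields
$$|\nabla\bar P_\tau|_1\le Kt^{-1/2+d\epsilon}.$$

Put $s=(t/2)^{1-2\kappa}$ and $J(z)=|P(s+\tau,s)(\delta_z-\delta_0)|_1$. By Lemma 4.1, for every $q\ge1$,
$$\|J(z)\|_q\le K\big(|z|\,t^{-1/2+d\epsilon}+t^{-\kappa}\big).$$
Let $Q$ be the ball of radius $s^{1/2}t^\epsilon$. Taking $q$ large, we get
$$\big\|\max_QJ\big\|_{2p}\le|Q|^{1/q}\max_{z\in Q}\|J(z)\|_q\le Kt^{-\kappa+(d+2)\epsilon}.$$
Since $v_s$ has zero sum and $s+\tau\le t$,
$$|v_t|_1\le\sum_z|v_s(z)|J(z)\le|v_s|_1\max_QJ+Ke^{-ct^\epsilon}.$$
Hölder's inequality proves the claim. The iterates of $\theta\mapsto(1-2\kappa)\theta+\kappa$ converge to $1/2$, so $1/2$ is admissible. By stationarity and time reversal, the same bound holds for every edge, every starting time and the transposed propagator.

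Finally, divide $[s,s+t]$ into three equal parts. On the outer parts, use the $\ell^1$ bound just proved, or stochasticity at an end with no gradient. On the middle part, use (3.5). This gives the stated bound without the exponential factor. Interpolating with (3.5), with a small weight on the latter, restores that factor at the cost of an arbitrarily small power of $\ell$. ∎

## 5 Dependence on the frozen mean

This section solves Problem 2. For a random space-time field $w$, write $[w]_p=\sup_{t,x}\|w_t(x)\|_p$.

**Lemma 5.1.** *Let $g$ and $f$ be bounded random fields, which may depend on $a$. Let $w$ be the bounded solution on $\mathbb R\times\mathbb T$ of*
$$(\partial_t+\nabla^*a\nabla+M)w=\nabla^*g+\ell^{-1}f.$$
*Then, for $p\ge1$ and $\epsilon>0$,*
$$[\nabla w]_p+\ell^{-1}[w]_p\le K\ell^\epsilon\big([g]_{2p}+[f]_{2p}\big).$$

*Proof.* Normalize so that $[g]_{2p}+[f]_{2p}=1$. Let $\omega=-\gamma|\cdot-x|/\ell$ and $u=e^\omega w$. By (3.8),
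$$\frac d{dt}|u|_2^2+c\ell^{-2}|u|_2^2\le K\big(|e^\omega g|_2^2+|e^\omega f|_2^2\big).$$
Integrate this inequality and use Minkowski's inequality. For every cube $Q$ of side at most $K\ell$, we obtain
$$\big\|\,|w_t1_Q|_2\big\|_{2p}\le K\ell^{d/2+1}.\tag{5.1}$$
In particular, $[Mw]_{2p}\le K\ell^{-1}$. Now write
$$w_t=P(t,t-\ell^2)w_{t-\ell^2}+\int_{t-\ell^2}^tP(t,s)\big(\nabla^*g_s+\ell^{-1}f_s-Mw_s\big)ds.$$
Let $i\in\{0,1\}$. By Lemma 4.2 and Hölder's inequality, the integral contributes to $[\nabla^iw]_p$ at most
$$K\ell^\epsilon\int_0^{\ell^2}\big(\langle\sigma\rangle^{-(i+1)/2}+\ell^{-1}\langle\sigma\rangle^{-i/2}\big)d\sigma\le K\ell^{1-i+2\epsilon}.$$
For the first term, partition the torus into boxes with sides comparable to $\ell$, and apply the Cauchy–Schwarz inequality in each. By Lemma 4.2 and (5.1), a box at distance $R$ from the point of evaluation contributes at most $K\ell^{1-i+\epsilon}e^{-cR/\ell}$. Summing over the boxes completes the proof. ∎

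*Proof of Lemma 2.3.* Let $\mathcal A=\partial_t+\nabla^*a\nabla+M$. For $I\subset\{1,2,3\}$, let $w^I$ be the derivative of $\phi_t$ with respect to the variables $y_{z_i}$, $i\in I$. Differentiating (3.2) gives
$$\begin{aligned}
\mathcal Aw^1&=\ell^{-2}\chi\delta_{z_1},\\
\mathcal Aw^{12}&=-\nabla^*\big(V'''\,\nabla w^1\nabla w^2\big),\\
\mathcal Aw^{123}&=-\nabla^*\big(V''''\,\nabla w^1\nabla w^2\nabla w^3+V'''(\nabla w^{12}\nabla w^3+\nabla w^{13}\nabla w^2+\nabla w^{23}\nabla w^1)\big).
\end{aligned}$$
By (3.9) and induction on $|I|$,
$$|w^I_t(x)|\le K\ell^Ke^{-c\max_{i\in I}|x-z_i|/\ell}.$$
The first equation has the form treated in Lemma 5.1, with $g=0$ and $|f|\le\ell^{-d-1}$. Applying that lemma successively, together with Hölder's inequality, we get for all $p$ and $\epsilon$
$$[\nabla w^I]_p+\ell^{-1}[w^I]_p\le K\ell^{-|I|(d+1)+\epsilon}.$$
Since $\widetilde G(y)=\mathbb E_WG(\phi_0)$, both assertions follow from the chain rule and Jensen's inequality. ∎

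*Proof of Lemma 2.4.* The sum $\sum_z\partial_z\widetilde G$ is constant: it equals $0$ for a local observable and $\ell^{-1}$ for $\ell^{-1}\phi(0)$. By Lemma 2.3, the functions
$$Z=\widetilde G-\sum_z(\mathbb E\partial_z\widetilde G)\,y_z,\qquad\partial_z\widetilde G,\qquad\partial_z\partial_{z'}\widetilde G$$
are therefore localized, uniformly in $z$ and $z'$.

We apply (3.10) to the first two. We omit the errors $K\ell^{-D}$, in which $D$ is arbitrary. Then
$$r(G)\le\operatorname{Var}Z\le K\ell^{d+2+\epsilon}\max_z\operatorname{Var}(\partial_z\widetilde G)\le K\ell^{2(d+2+\epsilon)}\max_{z,z'}\|\partial_z\partial_{z'}\widetilde G\|_2^2.$$
By Lemma 2.3, this is at most $K\ell^{2(d+2)-4(d+1)+4\epsilon}=K\ell^{-2d+4\epsilon}$.

Now suppose that (H2) holds and $G$ is odd. Then the law of $y$ is symmetric, and $\partial_z\partial_{z'}\widetilde G$ is odd, so it has mean zero. We may apply (3.10) a third time, and obtain
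$$r(G)\le K\ell^{3(d+2)-6(d+1)+5\epsilon}=K\ell^{-3d+5\epsilon}.\qquad∎$$

## 6 Recombining the two problems

*Proof of Lemma 2.1.* Let $h$ and $h'$ have zero sum, and put $\partial_hH=\langle\nabla h,V'(\nabla\phi)\rangle$. Integration by parts in (1.1) gives
$$\mathbb E\,\partial_hH=0,\qquad\mathbb E[\partial_hH\,\langle h',\phi\rangle]=\langle h,h'\rangle,\qquad\mathbb E(\partial_hH)^2=\langle\nabla h,\bar a\nabla h\rangle.$$
Since $\mathbb E\phi=0$, the affine projection of $\partial_hH$ is $\langle\mathcal C^{-1}h,\phi\rangle$. Its variance is $\langle h,\mathcal C^{-1}h\rangle$. The remainder has variance $\langle\nabla h,\Sigma\nabla h\rangle$, and Pythagoras' theorem gives the identity. ∎

*Proof of Lemma 2.2.* Consider the stationary field $\Phi_x=(F_x,G_x,\phi(x))$. Let $X(k)$ be the Fourier symbol of its averaged conditional covariance given $y$. Let $R(k)$ be the symbol of the covariance of $\rho[\Phi_x]$. Both are nonnegative Hermitian matrices. We write them in blocks, with index $1$ for $(F,G)$ and index $2$ for $\phi$.

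By (2.1) and the inequalities at the start of Section 3,
$$X_{11}(k)\le K,\qquad X_{22}(k)\ge c/\widehat L(k).\tag{6.1}$$
The first bound uses the fact that $F$ and $G$ depend only on gradients.

*Step 1: an exact formula.* Subtract from $\Phi$ its projection onto the affine functions of $y$. What remains is the orthogonal sum of $\Phi-\widetilde\Phi$ and $\rho[\Phi]$, so its covariance has symbol $X+R$.

Projecting $(F,G)$ further onto the remainder of $\phi$ produces the Schur complement $S(X+R)$. Here
$$S(X)=X_{11}-X_{12}X_{22}^{-1}X_{21},\qquad\langle v,S(X)v\rangle=\min_{b\in\mathbb C}\langle(v,b),X(v,b)\rangle.$$
In total we have projected onto the affine functions of $(\phi,y)$. By (2.3), these are the affine functions of $(\phi^\circ,m,\xi)$, and $(m,\xi)$ is independent of $\phi^\circ$. Hence $S(X+R)$ is exactly the symbol of the covariance of $(F^\perp,G^\perp)$.

*Step 2: comparison with $S(X)$.* The minimizer for $X$ is $b=-X_{22}^{-1}X_{21}v$. By (6.1),
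$$|b|^2\le\frac{\langle v,X_{11}v\rangle}{X_{22}}\le K\widehat L|v|^2.$$
Using this $b$ as a competitor for $X+R$, we obtain
$$0\le S(X+R)-S(X)\le2R_{11}+K\widehat LR_{22}\,I.$$
The entries of a nonnegative matrix are bounded by its trace. Thus the kernels of $S(X+R)$ and $S(X)$ differ at every point by at most
$$KN^{-d}\sum_k\big(\operatorname{tr}R_{11}+\widehat LR_{22}\big)=K\Big(r(F)+r(G)+\sum_ir(\nabla_i\phi(0))+r(\ell^{-1}\phi(0))\Big).$$

*Step 3: locality of $S(X)$.* By (3.4) and (3.9), the kernel of $X$ is bounded by $K\ell^2e^{-\gamma|x|/\ell}$. It remains to treat the inverse of the operator $\Gamma$ with symbol $X_{22}$.

For a deterministic $f$, (3.4) gives $\Gamma f=\mathbb Ew_t$, where $w$ is the stationary solution of $\mathcal Aw=f$. Let $\omega$ be as in (3.8), and put $u=e^\omega w$. By stationarity, the time derivative of $\mathbb E|u|_2^2$ vanishes. Therefore
$$c\,\mathbb E\langle u,Lu\rangle\le\mathbb E|\langle u,e^\omega f\rangle|,$$
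which implies $|L^{1/2}e^\omega\Gamma f|_2\le K|L^{-1/2}e^\omega f|_2$.

Take $\omega=\gamma|\cdot-z|/\ell$. The matrix function
$$T(\zeta)=L^{1/2}e^{\zeta\omega}\Gamma e^{-\zeta\omega}L^{1/2}$$
is holomorphic and has norm at most $K$ for $|\zeta|\le1$. By (6.1), $T(0)\ge c$. Cauchy's estimate then shows that $\|T(\zeta)^{-1}\|\le K$ for $|\zeta|\le c$. Since $\|L\|\le K$, we get
$$|\Gamma^{-1}(x,z)|\le Ke^{-c|x-z|/\ell}.$$
So the kernel of $S(X)$ is at most $K\ell^Ke^{-c|x|/\ell}$, and the lemma follows. ∎

*Proof of Theorem 2.5.* For bounded $|x|$, it suffices to note that $F$ and $G$ have bounded variances by (3.1). For large $|x|$, take $\ell=\lfloor|x|^{1-\epsilon}\rfloor$. Then $4\ell+1\le N$, and $\ell^Ke^{-c|x|/\ell}$ is smaller than any power of $|x|^{-1}$.

Combine Lemmas 2.2 and 2.4, noting that $\nabla_i\phi(0)$ and $\phi(0)$ are odd, and rename $\epsilon$. Finally, $V_i'(\nabla_i\phi(0))$ is a local observable by (H1), and it is odd under (H2). This gives the bounds on $\Sigma$. ∎

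*Proof of Corollary 2.6.* Along a subsequence, $\bar a-\Sigma$ converges pointwise to a kernel $B$. By Theorem 2.5, the convergence is dominated in $\ell^1$, and $|B(x)|\le K(1+|x|)^{-nd+\epsilon}$. The gradients have uniformly bounded moments by (3.1), so their covariances also converge.

Put $\eta_j(k)=e^{ik_j}-1$ and $p=\eta^*\widehat B\eta$. Lemma 2.1 and (3.1) give
$$\widehat{\mathcal G}=\eta\eta^*/p,\qquad p\ge\lambda|\eta|^2.$$

Let $s=(n-1)d$. Denote by $\mathcal S$ the class of kernels $E$ such that, for every $b<s$,
$$|E(x)|\le K_b(1+|x|)^{-d-b},\qquad|\widehat E(k)|\le K_b|k|^b.$$
Given the first condition, the second says that the moments of $E$ of order at most $s-1$ vanish.

Truncate $B$ at a large radius, restore these moments by a small correction with finite support, and symmetrize. We obtain a finitely supported $B^g$ with
$$B-B^g\in\mathcal S,\qquad p^g:=\eta^*\widehat{B^g}\eta\ge\tfrac\lambda2|\eta|^2.$$
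The symbol $\widehat{\mathcal G^g}=\eta\eta^*/p^g$ is smooth away from $0$. At $0$ it has an expansion in homogeneous functions of degrees $0,1,2,\dots$. By the usual dyadic decomposition, $|\nabla^j\mathcal G^g(x)|\le K_j(1+|x|)^{-d-j}$, and $\mathcal G^g$ has an expansion in homogeneous functions of degrees $-d,-d-1,\dots$.

We claim that convolution with $\mathcal G^g$ preserves $\mathcal S$. The condition on the symbol is clear. For the decay, fix $b\in(s-1,s)$. In $\sum_zE(z)\mathcal G^g(x-z)$, we may subtract from $\mathcal G^g(x-z)$ its discrete Taylor polynomial in $z$ of degree $s-1$.

On $|z|\le|x|/2$, the remainder is at most $K(1+|z|)^s|x|^{-d-s}$, so this region contributes $K|x|^{-d-b}$. On $|z|>|x|/2$, the polynomial contributes $K|x|^{-d-b}$, and the kernel contributes $K|x|^{-d-b}\log|x|$. Since $b<s$ is arbitrary, the claim follows.

Now put $q=p/p^g\ge c$. Then $q-1=\operatorname{tr}\big((\widehat B-\widehat{B^g})\widehat{\mathcal G^g}\big)$ is the symbol of an element of $\mathcal S$. Jaffard's theorem [18] states that if a matrix on $\mathbb Z^d$ is invertible on $\ell^2$ and has off-diagonal decay of polynomial order greater than $d$, then its inverse has the same decay. Hence $1/q-1$ is also the symbol of an element of $\mathcal S$. Since
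$$\widehat{\mathcal G}-\widehat{\mathcal G^g}=(1/q-1)\widehat{\mathcal G^g},$$
we conclude that $\mathcal G-\mathcal G^g\in\mathcal S$.

Finally, $1/p-1/p^g=O(|k|^{b-2})$ is integrable, so its kernel $A$ tends to zero at infinity. The second differences of $A$ are entries of $\mathcal G-\mathcal G^g$. Summing twice along a coordinate ray that leads away from the origin gives $A(x)=O(|x|^{2-nd+\epsilon})$. The two variances in the corollary differ by $2A(0)-2A(x)$. ∎

## 7 Conclusion

We have shown that the self-energy of a smooth uniformly convex gradient field decays with the exponents of perturbation theory, with no smallness assumption. Freezing the local mean produced a massive model, whose contribution has short range. The remaining contribution was controlled by the nonlinear response to the frozen mean. Each order of that response costs a factor $\ell^{-d+\epsilon}$ in variance, and the first order cancels.

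Two refinements are not proved here. We have not removed the $\epsilon$ from the exponents. We have also not identified the leading coefficient of $\Sigma$, or shown that it is nonzero for a fixed non-quadratic potential. The optimality in Remark 2.8 concerns general observables and bounds that are uniform over a family of potentials.

## References

1. S. Armstrong and P. Dario, Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models, *Electron. J. Probab.* 29 (2024).
2. S. Armstrong and W. Wu, $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model, *Comm. Pure Appl. Math.* 75 (2022).
3. D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.
4. R. Bauerschmidt, T. Bodineau and B. Dagallier, Stochastic dynamics and the Polchinski equation: an introduction, *Probab. Surv.* 21 (2024).
5. J. Bourgain, On a homogenization problem, *J. Stat. Phys.* 172 (2018).
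6. H. J. Brascamp and E. H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976).
7. S. Chatterjee, Fluctuations of eigenvalues and second order Poincaré inequalities, *Probab. Theory Related Fields* 143 (2009).
8. J. G. Conlon and A. Fahim, Long range correlation inequalities for massless Euclidean fields, *Illinois J. Math.* 59 (2015).
9. T. Delmotte and J.-D. Deuschel, On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model, *Probab. Theory Related Fields* 133 (2005).
10. M. Duerinckx, Non-perturbative approach to the Bourgain–Spencer conjecture in stochastic homogenization, *J. Math. Pures Appl.* 176 (2023).
11. M. Duerinckx, A. Gloria and M. Lemm, A remark on a surprising result by Bourgain in homogenization, *Comm. Partial Differential Equations* 44 (2019).
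12. M. Duerinckx and F. Otto, Higher-order pathwise theory of fluctuations in stochastic homogenization, *Stoch. Partial Differ. Equ. Anal. Comput.* 8 (2020).
13. R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, *Geom. Funct. Anal.* 23 (2013).
14. T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model, *Comm. Math. Phys.* 185 (1997).
15. K. Gawędzki and A. Kupiainen, Lattice dipole gas and $(\nabla\phi)^4$ models at long distances: decay of correlations and scaling limit, *Comm. Math. Phys.* 92 (1984).
16. G. Giacomin, S. Olla and H. Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, *Ann. Probab.* 29 (2001).
17. B. Helffer and J. Sjöstrand, On the correlation for Kac-like models in the convex case, *J. Stat. Phys.* 74 (1994).
18. S. Jaffard, Propriétés des matrices « bien localisées » près de leur diagonale et quelques applications, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 7 (1990).
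19. M. Keller and M. Lemm, Asymptotic expansion of the annealed Green's function and its derivatives, *Math. Res. Lett.* 30 (2023).
20. J. Kim and M. Lemm, On the averaged Green's function of an elliptic equation with random coefficients, *Arch. Ration. Mech. Anal.* 234 (2019).
21. D. Marahrens and F. Otto, Annealed estimates on the Green function, *Probab. Theory Related Fields* 163 (2015).
22. A. Naddaf and T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, *Comm. Math. Phys.* 183 (1997).
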